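\documentclass[letterpaper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
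\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}
\title[Generating modules over noetherian algebras]{Generating modules over noetherian algebras and Serre's problem for enveloping algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a right noetherian algebra of finite Krull dimension over an infinite field. The known noncommutative forms of the theorems of Forster--Swan, Serre and Bass give bounds which grow with the Krull dimension of $R$. We show that the dimension of each prime factor of $R$ may be divided by its PI degree. In particular, prime factors which satisfy no polynomial identity contribute no dimension term at all. The resulting criterion is sharp. As an application, we prove a Quillen--Suslin theorem for enveloping algebras: if $\g$ is any finite-dimensional Lie algebra over an algebraically closed field of characteristic zero, then every finitely generated projective $U(\g)$-module of rank at least two is free. We also bound the stable rank of generalized Weyl algebras over base rings of arbitrary dimension.
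\end{abstract}

\maketitle

\section{Introduction}

We work over an infinite field $\kk$. Every ring is a $\kk$-algebra and, unless we say otherwise, a module is a finitely generated right module.

The noncommutative scheme of a graded algebra is obtained from its graded modules by discarding the finite-dimensional ones \cite{AZ}. Building on work of Sierra \cite{sierra} and Smith \cite{smith} on the first Weyl algebra, Won \cite{won} described these schemes for the generalized Weyl algebras $A(f)$ with $f$ quadratic, which are the infinite-dimensional primitive factors of $U(\mathfrak{sl}_2)$. The description hinges on whether a certain family of projective modules generates all graded modules. This fails exactly when two distinct roots of $f$ differ by an integer, that is, when $A(f)$ has a nonzero finite-dimensional module, and such modules are the only obstruction \cite[Proposition 4.18]{won}. The argument uses that $A(f)$ has Krull dimension one.

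We study the quantitative form of the generation problem, for ungraded modules and in any dimension: when does one given projective module map onto a given module? We find that, apart from an inequality of ranks, the obstructions again come from finite-dimensional representations. More precisely, they come from the factor rings which satisfy a polynomial identity (PI). The answer is stated in terms of the following invariants.

\begin{definition}\label{invariants}
Let $\pp$ be a prime ideal of a right noetherian ring $R$. Let $Q(\pp)$ be the Goldie quotient ring of $R/\pp$ and let $Z(\pp)$ be its center. We write $\dim \pp$ for the classical Krull dimension of $R/\pp$, and for a module $M$ we put
\[
\deg \pp = [Q(\pp):Z(\pp)]^{1/2}, \qquad
\rk_\pp M = \frac{\operatorname{length}(M \otimes_R Q(\pp))}{\operatorname{length}(Q(\pp))}.
\]
The \emph{support} $\Supp M$ is the set of primes $\pp$ such that $M/M\pp$ is a faithful $R/\pp$-module.
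\end{definition}

Thus $\deg\pp$ is the PI degree of $R/\pp$, and it is infinite when $R/\pp$ is not PI.

For commutative rings, the basic results on this problem are the Forster--Swan theorem \cite{forster, swan}, Serre's splitting theorem \cite{serre}, and the stable range and cancellation theorems of Bass \cite{bass}. Eisenbud and Evans gave them a common proof in \cite{EE}. Warfield extended the Forster--Swan theorem to fully bounded rings \cite{warfield}, and Stafford extended the theory to all noetherian rings. Here $\Kdim$ is Krull dimension in the sense of Gabriel and Rentschler, and $\sr$ is the stable rank.

\begin{theorem}[Stafford, \cite{st81}]\label{staffordthm}
Let $R$ be a left and right noetherian ring of finite Krull dimension. Then every module $M$ is generated by $\max_\pp\{ \lceil \rk_\pp M \rceil + \Kdim R/\pp \}$ elements, and $\sr R \leq \Kdim R + 1$.
\end{theorem}

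Coutinho proved a version for right noetherian rings in \cite{coutinho}. Bounds which do not grow with the dimension are known for some special families. Over the Weyl algebras in characteristic zero, Stafford showed that right ideals have two generators and that projective modules of rank at least two are free \cite{st78}. His conjecture that torsion modules over these algebras are cyclic was recently proved by Albert, Moser and Philipp \cite{AMP}. There are related results for differential operators on smooth affine varieties \cite{CH}, polynomial rings over division rings \cite{st80}, and generic quantum polynomial rings \cite{artamonov}. We refer to \cite{bellamy} for the history.

Our main theorem identifies, for a general noetherian algebra, the part of the Krull dimension which matters.

\begin{definition}\label{dominates}
A projective module $P$ \emph{dominates} a module $M$ at the prime $\pp$ if either $\pp \notin \Supp M$, or
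\[
\begin{cases}
\rk_\pp P \geq \rk_\pp M + \dfrac{\dim \pp}{\deg \pp}, & \text{when $R/\pp$ is PI,}\\[2ex]
\rk_\pp P > \rk_\pp M, & \text{when $R/\pp$ is not PI.}
\end{cases}
\]
\end{definition}

\begin{theorem}[Theorem~\ref{main}]\label{intromain}
Let $R$ be a right noetherian $\kk$-algebra of finite Krull dimension, let $P$ be a projective module, and let $M$ be any module.
\begin{enumerate}
\item If $P$ dominates $M$ at every prime, then there is a surjection $P \to M$.
\item If $P$ dominates $M$ at every prime not containing the ideal $I$, then every surjection $P \to M/MI$ lifts to a surjection $P \to M$.
\end{enumerate}
\end{theorem}

For commutative $R$ and free $P$, part (1) is Forster's bound. Neither inequality in Definition~\ref{dominates} can be weakened (Remark~\ref{sharp}). In Corollary~\ref{serrebass} we deduce splitting and cancellation theorems, together with the bound
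\[
\sr R \leq 1 + \max\left\{1,\ \sup_{R/\pp \text{ PI}} \left\lceil \frac{\dim \pp}{\deg \pp} \right\rceil \right\}.
\]

Part (2) of Theorem~\ref{intromain} lets us carry results of commutative algebra from a small factor of $R$ up to $R$ itself. Our main example is the enveloping algebra $U(\g)$ of a finite-dimensional Lie algebra. Projective $U(\g)$-modules are stably free. When $\g$ is abelian they are free, by the solution of Serre's problem due to Quillen \cite{quillen} and Suslin \cite{suslin76}. When $\g$ is not abelian, there are nonfree projective modules of rank one \cite{st85}; see also \cite{IW}. Theorem~\ref{staffordthm} gives freeness in ranks greater than $\Kdim U(\g)$. We close the gap between these two results.

\begin{theorem}[Theorem~\ref{enveloping}]\label{introenv}
Suppose $\kk$ is algebraically closed of characteristic zero, and let $\g \neq 0$ be a finite-dimensional Lie algebra. Then every projective $U(\g)$-module of rank at least two is free. Moreover, $\sr U(\g) = \max\{2, \sr U(\g/[\g,\g])\}$.
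\end{theorem}

For instance, the enveloping algebra of every nonzero semisimple Lie algebra has stable rank two. In Proposition~\ref{gwa} we return to generalized Weyl algebras, now over base rings of any dimension, and bound their stable rank by an analogue of the set of congruent roots.

The proof of Theorem~\ref{intromain} has two halves. We first show that a module whose ranks are all very small is cyclic, in a strong relative sense. We then show that a general map has a cokernel of very small rank at all primes of large degree. Several ingredients are older. Separating two elements of a module by an annihilator is an idea of Eisenbud and Robson \cite{ER} and Stafford \cite{st76}. The continuity of ranks in the patch topology is due to Stafford \cite{st81} and Goodearl \cite{goodearl}. Lemma~\ref{pencil} is a module version of a classical fact about pencils of matrices (compare \cite{flanders}), and the hyperplane argument in section~\ref{cutting} is modeled on \cite{EE}. A dimension divided by a matrix size also appears in Vaserstein's formula for the stable rank of a matrix ring \cite{vaserstein}, in Stafford's results on polynomial rings over simple rings \cite{st77}, and in Nistor's work on $C^*$-algebras \cite{nistor}.

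Our arguments need both the infinite base field and the finiteness of the Krull dimension, and we do not know whether either hypothesis can be removed. It would be particularly interesting to have an analogue of Theorem~\ref{intromain} for integral group rings of polycyclic groups, or of Theorem~\ref{introenv} in positive characteristic.

The paper is arranged as follows. Section~\ref{prelims} contains notation and two lemmas on pencils of maps. Sections~\ref{small} and \ref{genpos} carry out the two halves of the proof, and section~\ref{mainsec} combines them. The applications are in section~\ref{apps}.

\section{Preliminaries}\label{prelims}

In sections~\ref{prelims}--\ref{mainsec}, $R$ is a right noetherian $\kk$-algebra and $d$ is a nonnegative integer with $\Kdim R \leq d$. Our references for noetherian rings are \cite{GW} and \cite{MR}.

\subsection{Notation}
If $L$ is a submodule of $M$ and $M'$ is a factor of $M$, then $M'/L$ denotes the quotient of $M'$ by the image of $L$. For an ideal $I$, we write $V(I)$ for the set of primes containing $I$. ``Almost all'' means all but finitely many.

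We use the following facts from \cite[Chapter 6]{MR}. The zero module has Krull dimension $-1$. A module of Krull dimension $i \geq 0$ is \emph{$i$-critical} if its proper factors have smaller Krull dimension, and every module has a finite filtration with critical factors. We have $\dim \pp \leq \Kdim R/\pp \leq d$ for every prime $\pp$. A polynomial ring over $R$ in finitely many variables is again right noetherian of finite Krull dimension.

\subsection{Ranks and supports}\label{ranks}
The function $\rk_\pp$ is additive on short exact sequences of $R/\pp$-modules. For an exact sequence $M' \to M \to M'' \to 0$ of $R$-modules we have
\[
\rk_\pp M'' \leq \rk_\pp M \leq \rk_\pp M' + \rk_\pp M''.
\]
Let $a$ and $b$ be the lengths of $Q(\pp)$ and $M \otimes_R Q(\pp)$. Then $M^a \otimes_R Q(\pp)$ is free of rank $b$. Clearing denominators in a basis gives an exact sequence
\begin{equation}\label{almostfree}
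R^b \longrightarrow M^a \longrightarrow T \longrightarrow 0 \qquad \text{with } \rk_\pp M = b/a \text{ and } \rk_\pp T = 0.
\end{equation}

If $M \neq 0$, then the annihilator of any simple factor of $M$ lies in $\Supp M$. Also $\Supp (M/MI) = V(I) \cap \Supp M$. Therefore
\begin{equation}\label{nakayama}
M = MI \quad \text{if and only if} \quad V(I) \cap \Supp M = \emptyset.
\end{equation}

By Posner's theorem, $R/\pp$ is PI if and only if $\deg \pp < \infty$, and in this case $Q(\pp)$ is obtained from $R/\pp$ by inverting the nonzero central elements \cite[Chapter 13]{MR}. It is always true that $\rk_\pp M > 0$ implies $\pp \in \Supp M$, and Posner's theorem gives the converse when $\deg \pp < \infty$. For each $n$, the primes of degree at most $n$ form a Zariski closed set, defined by the values of the standard polynomial of degree $2n$.

\subsection{The patch topology}
The sets $V(I) \setminus V(I')$ form a basis of open and closed sets for the \emph{patch topology} on $\Spec R$. This topology is compact and Hausdorff, and the sets $V(\pp) \setminus V(I)$ with $I \supsetneq \pp$ form a basis of neighborhoods of $\pp$ (see \cite{goodearl, GW}). Neighborhoods and accumulation points of primes always refer to this topology.

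The support of a module $M$ is patch closed. Indeed, if $M/M\pp$ has annihilator $I \supsetneq \pp$, then $V(\pp) \setminus V(I)$ does not meet $\Supp M$.

\subsection{Pencils of maps}

\begin{lemma}\label{pencil}
Let $\ell$ be a function from $R/\pp$-modules to $\NN \cup \{\infty\}$ which is additive on short exact sequences. Let $\varphi, \psi \colon J \to N$ be homomorphisms of $R$-modules with $N\pp = 0$, and let $K = \ker \varphi$. If $\ell(N/\psi(K)) < \infty$, then for almost all $\lambda \in \kk$,
\[
\ell\bigl(\coker(\varphi + \lambda\psi)\bigr) \leq \ell\bigl(N/(\varphi(J) + \psi(K))\bigr).
\]
\end{lemma}

\begin{proof}
For $\lambda \neq 0$, the image of $\varphi + \lambda \psi$ contains $\psi(K)$. Replacing $N$ by $N/\psi(K)$, it is enough to prove the following: if $\ell(N) < \infty$ and $r = \ell(\im \varphi) \geq 1$, then $\ell(\im(\varphi + \lambda\psi)) < r$ for at most $r$ values of $\lambda$.

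Suppose that $\lambda_0, \dots, \lambda_r$ are distinct values with this property. Identify $J^r$ with the polynomials in $J[t]$ of degree less than $r$, and $N^{r+1}$ with the polynomials in $N[t]$ of degree at most $r$. Let $L$ be the image of $\varphi + t\psi \colon J^r \to N^{r+1}$. Filter $L$ by order of vanishing at $t = 0$. Each of the first $r$ factors contains a copy of $\im \varphi$, so $\ell(L) \geq r^2$. On the other hand, evaluation at $\lambda_0, \dots, \lambda_r$ is an automorphism of $N^{r+1}$ which carries $L$ into $\bigoplus_j \im(\varphi + \lambda_j \psi)$. Hence $\ell(L) \leq (r+1)(r-1)$, a contradiction.
\end{proof}

\begin{lemma}\label{fullrank}
Let $P$ be a projective $R/\pp$-module, let $J \subseteq P$ be a submodule, and let $N$ be an $R/\pp$-module. Then there is a map $\varphi \colon P \to N$ with $\rk_\pp \varphi(J) = \min\{\rk_\pp J, \rk_\pp N\}$.
\end{lemma}

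\begin{proof}
Choose $\varphi$ so that $\rk_\pp \varphi(J)$ is maximal, and suppose that equality fails. Then $K = J \cap \ker \varphi$ is nonzero and $C = N/\varphi(J)$ has positive rank. Choose $u \colon P \to R/\pp$ with $u(K) \neq 0$. The module $C/Cu(K)$ is unfaithful, so it has rank zero. Hence there is $n \in N$ such that the image of $nu(K)$ in $C$ has positive rank. Let $\psi(x) = nu(x)$. Apply Lemma~\ref{pencil} to the restrictions of $\varphi$ and $\psi$ to $J$, with $\ell$ the length of $- \otimes_R Q(\pp)$. It shows that $(\varphi + \lambda\psi)(J)$ has larger rank than $\varphi(J)$ for some $\lambda$, a contradiction.
\end{proof}

\section{Modules of small rank}\label{small}

In this section we show that a module of rank less than $2^{-d}$ at every prime is cyclic. We need a relative version, which is Corollary~\ref{smallcor}.

\subsection{Length functions at a prime}
For a prime $\pp$ and an integer $i \geq 0$, let $\SSS_i(\pp)$ be the class of $R/\pp$-modules having a finite filtration in which each factor either is unfaithful over $R/\pp$ or has Krull dimension less than $i$. This is a Serre subcategory. Since $\pp$ is prime, $\SSS_0(\pp)$ consists of the unfaithful $R/\pp$-modules. At the other extreme, $\SSS_{d+1}(\pp)$ contains all $R/\pp$-modules. Let $\ell_{i,\pp}$ denote length in the quotient of the category of $R/\pp$-modules by $\SSS_i(\pp)$. It is additive, and it vanishes exactly on $\SSS_i(\pp)$.

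\begin{lemma}\label{finite}
Let $X \subseteq \Spec R$ be patch closed. Suppose we are given $L_\pp \in \SSS_{i+1}(\pp)$ for each $\pp \in X$, and that $L_\qq$ is a factor of $L_\pp$ whenever $\pp \subseteq \qq$. Then $\sum_{\pp \in X} \ell_{i,\pp}(L_\pp) < \infty$.
\end{lemma}

\begin{proof}
Fix $\pp \in X$. The $R/\pp$-module $L_\pp$ has a finite filtration in which each factor is (a) unfaithful, (b) of Krull dimension less than $i$, or (c) faithful and $i$-critical. An $i$-critical module has length at most one in the quotient category, so $\ell_{i,\pp}(L_\pp) < \infty$.

Choose an ideal $I \supsetneq \pp$ which annihilates the factors of type (a). Let $\qq \in X$ with $\qq \supsetneq \pp$ and $\qq \not\supseteq I$. Then $L_\qq$ is filtered by quotients of the above factors, and these quotients are annihilated by $\qq$. In case (a) the quotient is annihilated by $I + \qq \supsetneq \qq$. In case (c) it is a proper quotient, since $\qq \neq \pp$. So in cases (b) and (c) it has Krull dimension less than $i$. Hence $L_\qq \in \SSS_i(\qq)$.

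This shows that $\{\qq \in X \mid \ell_{i,\qq}(L_\qq) \neq 0\}$ has no accumulation point in the compact space $X$. It is therefore finite.
\end{proof}

\subsection{Moving a generator}
A submodule of a module of small rank may have large rank at some primes. The next definition lets us avoid this difficulty.

\begin{definition}
A \emph{system of fibers} on a module $M$ over $X \subseteq \Spec R$ is a family of submodules $M[\pp] \supseteq M\pp$, for $\pp \in X$, such that $M[\pp] \subseteq M[\qq]$ whenever $\pp \subseteq \qq$. We write $M_\pp = M/M[\pp]$. A submodule $N$ is given the system $N[\pp] = N \cap M[\pp]$, so that $N_\pp$ is the image of $N$ in $M_\pp$.
\end{definition}

The subscript $\pp$ never denotes localization. For a right ideal $U$, we put $U_\pp = (U + \pp)/\pp$, and we identify an element $n$ of a module with the map $u \mapsto nu$ defined on $U$.

\begin{proposition}\label{smallprop}
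Let $X \subseteq \Spec R$ be patch closed, let $U$ be a right ideal, and let $0 \leq i \leq d+1$. Let $M$ be a module with a system of fibers over $X$, let $N \subseteq M$ be a submodule, and let $\varphi \colon U \to M$ be a homomorphism. Suppose that for all $\pp \in X$,
\[
\rk_\pp M_\pp < 2^{i-d} \rk_\pp U_\pp \quad \text{and} \quad M_\pp/(\varphi(U) + N) \in \SSS_i(\pp).
\]
Then there is $n \in N$ such that $M_\pp/(\varphi + n)(U) \in \SSS_i(\pp)$ for all $\pp \in X$.
\end{proposition}

\begin{proof}
We use descending induction on $i$, for all $M$, $N$ and $\varphi$ at once. There is nothing to prove when $i = d+1$, so let $i \leq d$. For $n \in N$ put
\[
C_\pp(n) = M_\pp/(\varphi+n)(U), \qquad \Lambda(n) = \sum_{\pp \in X} \ell_{i,\pp}(C_\pp(n)).
\]
By induction, there are elements $n \in N$ such that $C_\pp(n) \in \SSS_{i+1}(\pp)$ for all $\pp \in X$. For these, $\Lambda(n)$ is finite by Lemma~\ref{finite}. Choose one of them with $\Lambda(n)$ minimal. Replacing $\varphi$ by $\varphi + n$, we may assume that it is $n = 0$. Suppose for contradiction that $C_\rr(0) \notin \SSS_i(\rr)$ for some $\rr \in X$.

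Define right ideals $K_\pp = \varphi^{-1}(M[\pp])$ and $J_\pp = \varphi^{-1}(N + M[\pp])$, so that $K_\pp \subseteq J_\pp \subseteq U$. For each $z \in N$ there are exact sequences
\begin{gather}
0 \longrightarrow N_\pp/(\varphi + z)(J_\pp) \longrightarrow C_\pp(z) \longrightarrow M_\pp/(\varphi(U) + N) \longrightarrow 0, \label{seq1}\\
0 \longrightarrow N_\pp/zK_\pp \longrightarrow (M_\pp \oplus N_\pp)/(\varphi, z)(U) \longrightarrow C_\pp(0) \longrightarrow 0. \label{seq2}
\end{gather}
Call $z$ \emph{transverse} if $N_\pp/zK_\pp \in \SSS_{i+1}(\pp)$ for all $\pp \in X$. It is equivalent to require this of the middle term of \eqref{seq2}.

\emph{Step 1: there is a transverse element.} We have
\[
\rk_\pp(M_\pp \oplus N_\pp) \leq 2\rk_\pp M_\pp < 2^{i+1-d}\rk_\pp U_\pp.
\]
So the inductive hypothesis applies to the module $M \oplus N$, the submodule $0 \oplus N$, and the map $(\varphi, 0)$. It yields a transverse element $z_0$.

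\emph{Step 2: there is a transverse element $z$ such that the image of $zK_\rr$ in $D = N_\rr/\varphi(J_\rr)$ does not lie in $\SSS_i(\rr)$.} Write $K = K_\rr$. By \eqref{seq1}, $D$ lies in $\SSS_{i+1}(\rr)$ but not in $\SSS_i(\rr)$. So $D$ has a subquotient $T$ with $\Kdim T \leq i$ and $T \notin \SSS_i(\rr)$. Write $T = A/B$, where $B \subseteq A$ are submodules of $N$ containing the kernel of $N \to D$.

If $K \subseteq \rr$, then $U_\rr$ is a factor of $U/K$, which embeds in $M_\rr$. This is impossible, because $\rk_\rr M_\rr < \rk_\rr U_\rr$. Hence $K \not\subseteq \rr$, and so $T/TK$ is unfaithful over $R/\rr$. It follows that $TK \notin \SSS_i(\rr)$. Since $TK$ is noetherian, there is a single $y \in A$ with $(yK + B)/B \notin \SSS_i(\rr)$. As $yK \subseteq z_0K + (z_0 + y)K$, we can choose $z_1 \in \{z_0, z_0 + y\}$ with
\[
(z_1K + B)/B \notin \SSS_i(\rr).
\]

The element $z_1$ need not be transverse, and we now correct it by an element of $B$. For $\pp \in X$, consider
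\[
E_\pp = (M_\pp \oplus N_\pp)/\bigl((\varphi, z_1)(U) + (0 \oplus B)\bigr).
\]
The image of $0 \oplus A$ in $E_\pp$ is a factor of $T$, so it has Krull dimension at most $i$. Since $z_1 - z_0 \in A$, the quotient of $E_\pp$ by this image is a factor of $(M_\pp \oplus N_\pp)/(\varphi, z_0)(U)$. Hence $E_\pp \in \SSS_{i+1}(\pp)$. The inductive hypothesis, applied to $M \oplus N$, the submodule $0 \oplus B$, and the map $(\varphi, z_1)$, gives a transverse element $z \in z_1 + B$. The image of $zK$ in $D$ maps onto $(zK+B)/B = (z_1K+B)/B$, so $z$ has the required property.

\emph{Step 3: the contradiction.} Let $L_\pp = N_\pp/zK_\pp$. If $\pp \subseteq \qq$ then $K_\pp \subseteq K_\qq$, so $L_\qq$ is a factor of $L_\pp$. By Lemma~\ref{finite}, each $\ell_{i,\pp}(L_\pp)$ is finite, and it is zero outside a finite set $Y \subseteq X$. We may assume that $\rr \in Y$.

Let $\lambda \in \kk^\times$. Since $\varphi(K_\pp)$ has zero image in $M_\pp$, the module $N_\pp/(\varphi + \lambda z)(J_\pp)$ is a factor of $L_\pp$. By \eqref{seq1}, $C_\pp(\lambda z)$ lies in $\SSS_{i+1}(\pp)$ for all $\pp \in X$, and in $\SSS_i(\pp)$ for $\pp \notin Y$. For each $\pp \in Y$, apply Lemma~\ref{pencil} to the maps $\varphi, z \colon J_\pp \to N_\pp$, the first of which has kernel $K_\pp$. Together with \eqref{seq1}, this shows that for almost all $\lambda$ and all $\pp \in Y$,
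\[
\ell_{i,\pp}(C_\pp(\lambda z)) \leq \ell_{i,\pp}\bigl(N_\pp/(\varphi(J_\pp) + zK_\pp)\bigr) \leq \ell_{i,\pp}(C_\pp(0)).
\]
By Step 2, the second inequality is strict at $\rr$. As $\kk$ is infinite, we obtain $\Lambda(\lambda z) < \Lambda(0)$ for some $\lambda \neq 0$. This contradicts the minimality of $\Lambda(0)$.
\end{proof}

Taking $i = 0$ and $M[\pp] = M\pp$, we obtain the following.

\begin{corollary}\label{smallcor}
Let $X \subseteq \Spec R$ be patch closed and let $U$ be a right ideal. Suppose that $\rk_\pp M < 2^{-d}\rk_\pp U_\pp$ for all $\pp \in X$. If $\varphi \colon U \to M$ and $N \subseteq M$ satisfy $\varphi(U) + N = M$, then there is $n \in N$ such that $X \cap \Supp \coker(\varphi + n) = \emptyset$. \qed
\end{corollary}

In our setting this gives a quick proof of the continuity theorem.

\begin{lemma}[Stafford \cite{st81}, Goodearl \cite{goodearl}]\label{continuity}
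For each module $M$, the function $\pp \mapsto \rk_\pp M$ is patch continuous.
\end{lemma}

\begin{proof}
Fix $\pp$, take $a$, $b$, $T$ as in \eqref{almostfree}, and let $j \geq 1$. By Corollary~\ref{smallcor} with $X = \{\pp\}$ and $U = R$, there is $n \in T^j$ such that $\pp \notin \Supp(T^j/nR)$. Supports are patch closed. So for all $\qq$ near $\pp$ we have $\rk_\qq T \leq 1/j$, and hence $\rk_\qq M \leq \rk_\pp M + 1/j$. This proves upper semicontinuity.

Now choose an exact sequence $0 \to K \to (R/\pp)^t \to M/M\pp \to 0$. Then $\rk_\qq M \geq t - \rk_\qq K$ for $\qq \in V(\pp)$, with equality at $\pp$. Thus upper semicontinuity for $K$ gives lower semicontinuity for $M$.
\end{proof}

\section{Maps in general position}\label{genpos}

In this section we fix a projective module $P$, a map $\varphi \colon P \to M$, a submodule $N \subseteq M$ with $\varphi(P) + N = M$, and a real number $\eps > 0$. Our goal is the following result, in which $d/\infty = 0$.

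\begin{proposition}\label{genprop}
Let $X \subseteq \Spec R$ be patch closed. Suppose that each $\pp \in X$ satisfies one of the following conditions:
\begin{enumerate}[\upshape (a)]
\item $\rk_\pp M = 0$;
\item $\deg \pp < \infty$ and $\rk_\pp P - \rk_\pp M \geq \dim \pp/\deg \pp$;
\item $\max\{0, \rk_\pp M - \rk_\pp P\} + d/\deg \pp < \eps$.
\end{enumerate}
Then there is a map $\psi \colon P \to N$ such that $\rk_\pp \coker(\varphi + \psi) < \eps$ for all $\pp \in X$.
\end{proposition}

\subsection{Linear systems}
For a prime $\pp$, let $N_\pp$ be the image of $N$ in $M/M\pp$, and let $J_\pp \subseteq P/P\pp$ be the preimage of $N_\pp$ under $\varphi$. Since $\varphi$ induces an isomorphism $(P/P\pp)/J_\pp \cong (M/M\pp)/N_\pp$, we have
\begin{equation}\label{slack}
\rk_\pp J_\pp - \rk_\pp N_\pp = \rk_\pp P - \rk_\pp M.
\end{equation}
For the same reason, for every $\psi \colon P \to N$,
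\begin{equation}\label{samecoker}
\coker(\varphi + \psi) \otimes_R R/\pp \cong N_\pp/(\varphi + \psi)(J_\pp).
\end{equation}

A \emph{linear system} is a finite-dimensional $\kk$-vector space $W$ together with a linear map
\[
W \longrightarrow \kk \oplus \Hom_R(P,N), \qquad w \longmapsto (\tau(w), \psi_w),
\]
which need not be injective. Each $w \in W$ gives a map $\tau(w)\varphi + \psi_w \colon J_\pp \to N_\pp$. Let $\kk[W]$ be the ring of polynomial functions on $W$, and write $L[W] = L \otimes_\kk \kk[W]$ for any ring or module $L$. If $\{w_j\}$ is a basis of $W$ with dual basis $\{t_j\}$, we define the $R[W]$-module
\[
C_\pp(W) = \coker\Bigl(\, \sum_j t_j \bigl(\tau(w_j)\varphi + \psi_{w_j}\bigr) \colon J_\pp[W] \longrightarrow N_\pp[W] \Bigr).
\]
If $\pp \subseteq \qq$, then $C_\qq(W)$ is a factor of $C_\pp(W)$.

When $\pp$ is understood, we write $Q = Q(\pp)$, $Z = Z(\pp)$ and $W_Z = \Spec Z[W]$. By localization, the primes of $R[W]$ which contract to $\pp$ correspond to the primes of $Q[W] = Q \otimes_Z Z[W]$. Since $Q$ is simple with center $Z$, the ideals of $Q[W]$ are exactly the extensions of the ideals of $Z[W]$. So these primes correspond to the points $x \in W_Z$. If $x$ has residue field $\kappa(x)$, then the Goldie quotient ring at the corresponding prime is that of $Q \otimes_Z \kappa(x)$. We write $\rk_x$ for the rank at this prime, and we define
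\[
B_\pp(W) = \{0\} \cup \{x \in W_Z \mid \rk_x C_\pp(W) \geq \eps\}.
\]
For a subspace $W' \subseteq W$ we have $B_\pp(W') = B_\pp(W) \cap W'_Z$.

\begin{lemma}\label{cone}
The set $B_\pp(W)$ is a Zariski closed cone in $W_Z$.
\end{lemma}

\begin{proof}
We first show that $\rk_y C \leq \rk_x C$ whenever $C$ is a $Q[W]$-module and $x$ lies in the Zariski closure of $y$. By \eqref{almostfree}, applied at $x$, it suffices to show that $\rk_y T > 0$ implies $\rk_x T > 0$ for any $Q[W]$-module $T$.

Let $(\mathcal{O}, \mm)$ be the local ring at $x$ of the closure of $y$. The ring $Q \otimes_Z \mathcal{O}$ is prime and noetherian on both sides, and its quotient ring is the Goldie quotient ring at $y$. If $\rk_y T > 0$, then $T$ has a nonzero map to this quotient ring. Clearing denominators on the left gives a nonzero map $T \to Q \otimes_Z \mathcal{O}$. By Krull's intersection theorem, there is a largest $j$ such that the image lies in $Q \otimes_Z \mm^j$. We obtain a nonzero map from $T$ to $Q \otimes_Z \mm^j/\mm^{j+1}$, which is a free $Q \otimes_Z \kappa(x)$-module. Thus $\rk_x T > 0$.

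It follows that $B_\pp(W)$ is the union of the Zariski closures of its points, and each of these closures is patch open. By Lemma~\ref{continuity} for the ring $Q[W]$, the set $B_\pp(W)$ is patch closed, hence compact. So finitely many closures suffice, and $B_\pp(W)$ is Zariski closed. It is stable under scaling by $\kk^\times$ because $C_\pp(W)$ is a graded module. Since $\kk$ is infinite, it is a cone.
\end{proof}

Let $c_\pp(W) = \dim_\kk W - \dim B_\pp(W)$. The elements of $W^*$ which vanish on a given positive-dimensional component of $B_\pp(W)$ form a proper subspace, and $W^*$ is not a finite union of proper subspaces. So if $B_\pp(W) \neq \{0\}$, some hyperplane defined over $\kk$ lowers its dimension by one. No hyperplane lowers it by more than one. Hence
\begin{equation}\label{codim}
c_\pp(W) = \max\{\dim_\kk W' \mid W' \subseteq W \text{ and } B_\pp(W') = \{0\}\}.
\end{equation}

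\begin{lemma}\label{open}
For each integer $c$, the set $\{\pp \mid c_\pp(W) \geq c\}$ is patch open.
\end{lemma}

\begin{proof}
By \eqref{codim}, it suffices to show that if $B_\pp(W) = \{0\}$, then $B_\qq(W) = \{0\}$ for all $\qq$ near $\pp$. Let $Y$ be the set of primes $\mathfrak{P}$ of $R[W]$ such that $W^* \not\subseteq \mathfrak{P}$ and $\rk_{\mathfrak{P}} C_\pp(W) \geq \eps$. By Lemma~\ref{continuity} for the ring $R[W]$, the set $Y$ is patch closed, hence compact. The contraction map $\Spec R[W] \to \Spec R$ is patch continuous, so the image $Y'$ of $Y$ is patch closed. By hypothesis $\pp \notin Y'$. If $\qq \in V(\pp) \setminus Y'$, then $B_\qq(W) = \{0\}$, since $C_\qq(W)$ is a factor of $C_\pp(W)$.
\end{proof}

\subsection{Linear systems at one prime}

\begin{lemma}\label{oneprime}
If $\pp$ satisfies one of the conditions of Proposition~\ref{genprop}, then there is a linear system $W$ with $c_\pp(W) > \dim \pp$.
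\end{lemma}

\begin{proof}
Put $J_Q = J_\pp \otimes_R Q$ and $N_Q = N_\pp \otimes_R Q$. In case (a) we have $N_Q = 0$, and any linear system of dimension $d+1$ will do. So assume (b) or (c).

\emph{Case 1: $m = \deg \pp$ is finite.} Every $Q$-linear map $J_Q \to N_Q$ extends to $P \otimes_R Q$. Since $Q$ is a central localization of $R/\pp$ and $P$ is projective, it follows that the image of $\Hom_R(P,N)$ spans $\Hom_Q(J_Q, N_Q)$ over $Z$. Choose $W$ of dimension greater than $d$, with $\tau = 0$, such that $W \otimes_\kk Z \to \Hom_Q(J_Q,N_Q)$ is surjective.

Over an algebraic closure of $Z$, the space $\Hom_Q(J_Q,N_Q)$ becomes the space of $b \times a$ matrices, where $a = m\rk_\pp J_\pp$ and $b = m \rk_\pp N_\pp$. A matrix of rank $b - j$ corresponds to a map whose cokernel has rank $j/m$ in the sense of Definition~\ref{invariants}. Put $j = \lceil \eps m \rceil \geq 1$. Then $B_\pp(W)$ consists of the origin and the preimage of the variety of matrices of rank at most $b - j$. By \eqref{slack}, in case (b) we have $a - b + j > \dim \pp$, and in case (c) we have $a - b + j > d$. So this variety is either empty or of codimension $j(a - b + j) > \dim \pp$, as required.

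\emph{Case 2: $\deg \pp$ is infinite.} Here (c) holds. Let $\Delta$ be the endomorphism ring of the simple $Q$-module. This division ring is infinite-dimensional over its center $Z$. An algebra which is algebraic of bounded degree is PI, so by Kaplansky's theorem the degrees over $Z$ of the elements of $\Delta$ are not bounded. We can therefore choose $\theta \in \Delta$ such that $h = [Z(\theta):Z]$, which may be infinite, satisfies
\begin{equation}\label{thetachoice}
\max\{0, \rk_\pp M - \rk_\pp P\} + \frac{d \rk_\pp N_\pp}{h} < \eps.
\end{equation}
Write $N_Q$ as a direct sum of simple modules and let $\theta$ act diagonally on it.

Let $\overline{N}$ be the image of $N$ in $N_Q$, and let $N'$ be the set of $n \in \overline{N}$ such that $\theta^j n \in \overline{N}$ for $0 \leq j \leq d$. Every element of $N_Q/\overline{N}$ is torsion, so the submodule $N'$ has the same rank as $N_\pp$. By Lemma~\ref{fullrank} and \eqref{slack}, there is a map $\gamma \colon P/P\pp \to N'$ such that $N'/\gamma(J_\pp)$ has rank $\max\{0, \rk_\pp M - \rk_\pp P\}$. Lift $\theta^j \gamma$ to a map $\psi_j \colon P \to N$. Let $W = \kk^{d+1}$, with the basis vectors mapping to $(0,\psi_0), \dots, (0,\psi_d)$.

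Let $x \neq 0$ be a closed point of $W_Z$, with residue field $F$. The fiber of $C_\pp(W)$ at $x$ is the cokernel of
\[
p(\theta)\circ\gamma \colon J_Q \otimes_Z F \longrightarrow N_Q \otimes_Z F,
\]
where $p \in F[t]$ is a nonzero polynomial of degree at most $d$. We claim that the cokernel of $p(\theta)$ on $N_Q \otimes_Z F$ has rank at most $d \rk_\pp N_\pp/h$.

If $\theta$ is transcendental over $Z$, then $p(\theta)$ is a nonzero element of the field $Z(\theta) \otimes_Z F$, and the cokernel is zero. Otherwise, let $\mu$ be the minimal polynomial of $\theta$. The ring $Z(\theta) \otimes_Z Q$ is simple artinian, so for some $s \geq 1$ the module $N_Q^s$ is free over it, necessarily of rank $s\rk_\pp N_\pp/h$. The cokernel of $p(\theta)$ on $(N_Q \otimes_Z F)^s$ is then free over $Q \otimes_Z F$, of rank
\[
\frac{s \rk_\pp N_\pp}{h} \cdot \dim_F F[t]/(\mu, p) \leq \frac{s d \rk_\pp N_\pp}{h}.
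\]
This proves the claim. By \eqref{thetachoice}, $\rk_x C_\pp(W) < \eps$. So the closed set $B_\pp(W)$ has no closed point other than $0$, and $c_\pp(W) = d+1$.
\end{proof}

\subsection{Cutting by hyperplanes}\label{cutting}

\begin{proof}[Proof of Proposition~\ref{genprop}]
Consider linear systems $W$ such that
\begin{equation}\label{invariant}
\tau \neq 0 \quad \text{and} \quad c_\pp(W) \geq \min\{\dim_\kk W, \dim \pp + 1\} \text{ for all } \pp \in X.
\end{equation}
We first show that one exists. By Lemmas~\ref{oneprime} and \ref{open}, for each $\pp \in X$ there is a linear system $W(\pp)$ such that $c_\qq(W(\pp)) > \dim \pp \geq \dim \qq$ for all $\qq$ in a neighborhood of $\pp$ contained in $V(\pp)$. Finitely many of these neighborhoods cover $X$. Take the direct sum of the corresponding linear systems and of a line on which $\tau \neq 0$. By \eqref{codim}, it satisfies \eqref{invariant}.

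Now choose $W$ of least dimension satisfying \eqref{invariant}, and suppose that $\dim_\kk W \geq 2$. Call $\pp \in X$ \emph{tight} if $c_\pp(W) = \dim \pp + 1 < \dim_\kk W$. We claim that there are only finitely many tight primes. Fix $c < \dim_\kk W$. The set $X_c = \{\pp \in X \mid c_\pp(W) \leq c\}$ is patch closed by Lemma~\ref{open}, and its members have dimension at most $c-1$ by \eqref{invariant}. If infinitely many of them had dimension $c - 1$, these would have an accumulation point $\pp \in X_c$. Since $V(\pp)$ is a neighborhood of $\pp$, one of them would strictly contain $\pp$. This gives $\dim \pp \geq c$, which is impossible. The claim follows.

Choose a hyperplane $W' \subset W$, other than $\ker \tau$, which contains no positive-dimensional component of $B_\pp(W)$ for any tight $\pp$. Let $\pp \in X$. If $\pp$ is tight, then $c_\pp(W') = c_\pp(W)$. If $c_\pp(W) = \dim_\kk W$, then $c_\pp(W') = \dim_\kk W'$. In the remaining case $c_\pp(W) \geq \dim \pp + 2$, and so $c_\pp(W') \geq \dim \pp + 1$. Thus $W'$ satisfies \eqref{invariant}, contrary to the choice of $W$.

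Therefore $W$ is spanned by a single vector $w$ with $\tau(w) = 1$, and $B_\pp(W) = \{0\}$ for all $\pp \in X$. In particular $w \notin B_\pp(W)$. By \eqref{samecoker}, this says that $\rk_\pp \coker(\varphi + \psi_w) < \eps$.
\end{proof}

\section{The generation theorem}\label{mainsec}

\subsection{Proof of the main theorem}
Fix a projective module $P$ and a module $M$. Call a set $X \subseteq \Spec R$ \emph{avoidable} if, for every $\varphi \colon P \to M$ and $N \subseteq M$ with $\varphi(P) + N = M$, there is a map $\psi \colon P \to N$ such that $X \cap \Supp \coker(\varphi + \psi) = \emptyset$.

\begin{lemma}\label{local}
Suppose that $P$ dominates $M$ at every prime outside $V(I)$. Then every $\pp \notin V(I)$ has an avoidable neighborhood.
\end{lemma}

\begin{proof}
If $\pp \notin \Supp M$, we can take the complement of $\Supp M$. So let $\pp \in \Supp M$.

Suppose that $\deg \pp < \infty$. Put $X = V(\pp) \setminus V(I)$ and $\eps = 1/\deg \pp$. Each $\qq \in X$ has degree at most $\deg \pp$, and it satisfies (a) or (b) of Proposition~\ref{genprop}. The length of $Q(\qq)$ is at most $\deg \pp$. So a module of rank less than $\eps$ at $\qq$ has rank zero there, and $\qq$ is not in its support. Hence $X$ is avoidable.

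Suppose now that $\deg \pp = \infty$. We will find a neighborhood inside $V(\pp)$. Since maps from $P$ to the image of $N$ in $M/M\pp$ lift to $N$, we may pass to $R/\pp$ and assume that $\pp = 0$. Let $s$ be the length of $Q(\pp)$ and let $U$ be a uniform right ideal. Then $\rk_\pp U = 1/s$. All ranks at $\pp$ are multiples of $1/s$, so $\rk_\pp P \geq \rk_\pp(M \oplus U)$. Put $\eps = 2^{-d}/(2s)$.

Note that $\rk_\qq U_\qq = 1 - \rk_\qq(R/U)$ for all $\qq$, and recall that the primes of degree at most any given integer form a Zariski closed set. By Lemma~\ref{continuity}, $\pp$ has a patch closed neighborhood $X$ such that for all $\qq \in X$,
\[
\rk_\qq U_\qq > \frac{1}{2s}, \qquad \rk_\qq(M \oplus U) - \rk_\qq P < \frac{\eps}{2}, \qquad \frac{d}{\deg \qq} < \frac{\eps}{2}.
\]
We show that $X$ is avoidable. Let $\varphi(P) + N = M$. Apply Proposition~\ref{genprop}, using condition (c), to the map $(\varphi, 0) \colon P \to M \oplus U$ and the submodule $N \oplus U$. We obtain maps $\psi \colon P \to N$ and $u \colon P \to U$ such that the cokernel $C$ of $(\varphi + \psi, u)$ satisfies
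\[
\rk_\qq C < \eps < 2^{-d} \rk_\qq U_\qq \quad \text{for all } \qq \in X.
\]
The module $C$ is the sum of the images of $U$ and of $N$. By Corollary~\ref{smallcor}, there is $n \in N$ such that the support of $C/G$ does not meet $X$, where $G = \{(nv, v) \mid v \in U\}$. The map $M \oplus U \to M$ given by $(m,v) \mapsto m - nv$ is surjective with kernel $G$. So it induces an isomorphism
\[
C/G \cong \coker(\varphi + \psi - nu).
\]
Since $\psi - nu$ maps $P$ into $N$, this completes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $I$ be an ideal of $R$, and suppose that the projective module $P$ dominates $M$ at every prime not containing $I$. Let $\varphi \colon P \to M$ and $N \subseteq M$ satisfy
\[
\varphi(P) + N = \varphi(P) + MI = M.
\]
Then there is a map $\psi \colon P \to NI$ such that $\varphi + \psi$ is surjective.
\end{theorem}

\begin{proof}
Let $Y \supsetneq V(I)$ be Zariski closed, and let $V(\pp)$ be an irreducible component of $Y$ with $\pp \notin V(I)$. By Lemma~\ref{local}, $V(\pp) \setminus V(I')$ is avoidable for some $I' \supsetneq \pp$. Let $Y'$ be the union of $V(I)$, $V(I')$, and the other components of $Y$. Then $Y' \subsetneq Y$ is closed and $Y \setminus Y'$ is avoidable. As $\Spec R$ is a noetherian space, repeating this gives a chain of closed sets
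\[
V(I) = Y_0 \subseteq Y_1 \subseteq \dots \subseteq Y_t = \Spec R
\]
in which each $Y_{j+1} \setminus Y_j$ is avoidable. Write $Y_j = V(I_j)$ with $I_0 = I$, $I_j \subseteq I$ and $I_t = 0$, repeating a term of the chain if necessary.

We construct maps $\varphi_j \in \varphi + \Hom_R(P, NI)$ with $\varphi_j(P) + MI_j = M$, starting from $\varphi_0 = \varphi$. Suppose we have $\varphi_j$. Since $\varphi_j(P) + N = M$, we have $MI_j \subseteq \varphi_j(P) + NI_j$, and so $\varphi_j(P) + NI_j = M$. Hence there is a map $\varphi_{j+1} \in \varphi_j + \Hom_R(P, NI_j)$ whose cokernel has support disjoint from $Y_{j+1} \setminus Y_j$. This support is also disjoint from $Y_j$, because $\varphi_{j+1}$ agrees with $\varphi_j$ modulo $MI_j$. By \eqref{nakayama}, $\varphi_{j+1}(P) + MI_{j+1} = M$. The last map $\varphi_t$ is surjective.
\end{proof}

Part (2) of Theorem~\ref{intromain} is the case $N = M$, and part (1) follows by taking $I = R$.

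\begin{remark}\label{sharp}
The Weyl algebra $A_1(\mathbb{C})$ has right ideals which are not principal, so the strict inequality in Definition~\ref{dominates} is needed. For the other inequality, Gorchinskiy \cite{gorchinskiy} constructs a commutative $\mathbb{C}$-algebra $S$ of dimension $n$ with a projective module $L$ of rank $b$ which is not generated by $n + b - 1$ elements. Let $P$ and $M$ be the modules over the matrix ring $M_m(S)$ which correspond to $S^{n+b-1}$ and $L$. Every prime $\pp$ has degree $m$, and $\rk_\pp P - \rk_\pp M = (n-1)/m$. So the inequality fails only at primes of dimension $n$, and only by $1/m$. Yet $P$ does not map onto $M$.
\end{remark}

\subsection{Stable rank, splitting and cancellation}
A row $(a_1, \dots, a_r)$ over $R$ is \emph{unimodular} if $\sum a_jR = R$. The \emph{stable rank} $\sr R$ is the least $r \geq 1$ such that, for every unimodular row $(a_1, \dots, a_{r+1})$, some row $(a_1 + a_{r+1}b_1, \dots, a_r + a_{r+1}b_r)$ is unimodular. The same property then holds for all larger $r$ \cite{vaserstein}. Let $E_r(R)$ be the group generated by the elementary $r \times r$ matrices. Define
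\[
\delta(R) = \sup\left\{ \frac{\dim \pp}{\deg \pp} \;\middle|\; R/\pp \text{ is PI} \right\},
\]
with $\delta(R) = 0$ if there is no such prime.

\begin{corollary}\label{serrebass}
Let $r = 1 + \max\{1, \lceil \delta(R) \rceil\}$, and let $P$ be a projective module with $\rk_\pp P \geq r$ for all primes $\pp$.
\begin{enumerate}
\item We have $\sr R \leq r$.
\item The module $P$ has a direct summand isomorphic to $R$.
\item If $P \oplus P' \cong L \oplus P'$ with $P'$ projective, then $P \cong L$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both $P$ and $R^r$ dominate $R$ at every prime. This gives (2). For (1), apply Theorem~\ref{main} with $I = R$, $\varphi = (a_1, \dots, a_r) \colon R^r \to R$ and $N = a_{r+1}R$.

For (3) we follow Bass. By adding a complement to $P'$ and using induction, we may assume that $P' = R$. Then $L$ is isomorphic to the kernel of a surjection $(\varphi, a) \colon P \oplus R \to R$. By Theorem~\ref{main} with $N = aR$, and the projectivity of $P$, there is $u \colon P \to R$ such that $\varphi' = \varphi + au$ is surjective. Choose $p \in P$ with $\varphi'(p) = 1 - a$. Precomposing with the automorphisms $(x,c) \mapsto (x, c + u(x))$ and $(x,c) \mapsto (x + pc, c)$ of $P \oplus R$ turns $(\varphi, a)$ first into $(\varphi', a)$ and then into $(\varphi', 1)$. The kernel of the last map is isomorphic to $P$.
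\end{proof}

When $\delta(R)$ is large, we can instead reduce to a PI factor of small degree.

\begin{corollary}\label{rows}
Let $I$ be an ideal which is contained in every prime $\pp$ with $\deg \pp < \dim \pp$.
\begin{enumerate}
\item We have $\sr R/I \leq \sr R \leq \max\{2, \sr R/I\}$.
\item Let $r \geq 3$. If $E_r(R/I)$ acts transitively on the unimodular rows of length $r$ over $R/I$, then $E_r(R)$ acts transitively on those over $R$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $r \geq 3$, the module $R^{r-1}$ dominates $R$ at every prime not containing $I$. Suppose that $(a_1, \dots, a_r)$ is unimodular and that $(a_1, \dots, a_{r-1})$ is unimodular modulo $I$. By Theorem~\ref{main} with $N = a_rR$, some row $(a_1 + a_rb_1, \dots, a_{r-1} + a_rb_{r-1})$ is unimodular. This proves the second inequality in (1). The first holds for any ideal of any ring \cite{vaserstein}.

For (2), elementary matrices lift from $R/I$ to $R$, so we may assume that our row is congruent to $(1, 0, \dots, 0)$ modulo $I$. By the previous paragraph, elementary operations make its first $r-1$ entries unimodular. Further operations make the last entry equal to $1$, and then carry the row to $(1,0,\dots,0)$.
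\end{proof}

\section{Enveloping algebras and generalized Weyl algebras}\label{apps}

In this section $\kk$ is algebraically closed. We treat enveloping algebras first, then algebras with few finite-dimensional modules, and finally generalized Weyl algebras. In each case we use the following standard fact \cite[\S 13.10]{MR}. A finitely generated prime PI algebra of PI degree $m$ has zero Jacobson radical, and its simple modules have dimension at most $m$ over $\kk$.

\subsection{Enveloping algebras}

\begin{theorem}\label{enveloping}
Let $\kk$ have characteristic zero and let $\g \neq 0$ be a finite-dimensional Lie algebra.
\begin{enumerate}
\item For $r \geq 3$, the group $E_r(U(\g))$ acts transitively on the unimodular rows of length $r$.
\item Every projective $U(\g)$-module of rank at least two is free.
\item We have $\sr U(\g) = \max\{2, \sr U(\g/[\g,\g])\}$.
\end{enumerate}
\end{theorem}

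\begin{proof}
Let $R = U(\g)$ and $d = \dim_\kk \g$. Then $R$ is a noetherian domain with $\Kdim R \leq d$. Let $\mathfrak{n} = [\g, \operatorname{rad}\g]$. This ideal annihilates every finite-dimensional simple $\g$-module, and $\g/\mathfrak{n} \cong \mathfrak{s} \times \mathfrak{a}$ with $\mathfrak{s}$ semisimple and $\mathfrak{a} = \g/[\g,\g]$ \cite[\S 1.7]{dixmier}. Put $S = U(\mathfrak{a})$, which is a commutative polynomial ring.

By Weyl's dimension formula, there are only finitely many simple $\mathfrak{s}$-modules $V_1, \dots, V_t$ of dimension at most $d$. Let $m_j = \dim_\kk V_j$, with $V_1$ the trivial module. By the density theorem, we have a surjection
\[
R \longrightarrow U(\mathfrak{s}) \otimes_\kk S \longrightarrow \prod_{j=1}^t M_{m_j}(S).
\]
Let $I$ be its kernel. Every simple $R$-module of dimension at most $d$ is the tensor product of some $V_j$ with a character of $\mathfrak{a}$, so it is annihilated by $I$. If $\deg \pp < \dim \pp$, then $\deg \pp < d$, so $\pp$ is an intersection of annihilators of such modules. Hence $I \subseteq \pp$, and Corollary~\ref{rows} applies to $I$.

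(1) By Corollary~\ref{rows}, it suffices to prove transitivity over $M_m(S)$. A unimodular row of length $r$ over this ring is a right invertible $m \times rm$ matrix $v$ over $S$. Its kernel is free by the Quillen--Suslin theorem \cite{quillen, suslin76}. So $v\alpha = (1_m, 0, \dots, 0)$ for some $\alpha \in GL_{rm}(S)$. After scaling the last column of $\alpha$, we may assume that $\det \alpha = 1$. Suslin proved that $SL_n(S) = E_n(S)$ for all $n \geq 3$ \cite{suslin77}, so $\alpha \in E_{rm}(S)$. Finally, $E_{rm}(S) \subseteq E_r(M_m(S))$. Indeed, an elementary matrix whose nonzero off-diagonal entry lies in a diagonal block is the commutator of two elementary matrices whose entries lie outside those blocks.

(2) Every projective $U(\g)$-module is stably free \cite[Chapter 12]{MR}. By induction, it suffices to show that $P$ is free when $P \oplus R \cong R^{r}$ with $r \geq 3$. In this case $P$ is isomorphic to the kernel of a unimodular row of length $r$. By (1), it is isomorphic to the kernel of $(1,0,\dots,0)$.

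(3) Vaserstein's formula \cite{vaserstein} states that $\sr M_m(S) = 1 + \lceil (\sr S - 1)/m \rceil$. Since $m_1 = 1$, we get $\sr R/I = \sr S$. By Corollary~\ref{rows}, it remains to show that $\sr R \neq 1$. For $0 \neq x \in \g$, the row $(x, 1 - x^2)$ is unimodular. For every $b \in R$, the element $x + (1 - x^2)b$ has positive degree in the standard filtration, so it is not a unit.
\end{proof}

\subsection{Algebras with few finite-dimensional modules}

\begin{proposition}\label{few}
Let $R$ be a finitely generated right noetherian algebra of finite Krull dimension. Suppose that, up to isomorphism, $R$ has only finitely many simple modules of each finite dimension. Then $\sr R \leq 2$, and every stably free module of rank at least two is free. If $M$ is a module and $\rho = \max_\pp \rk_\pp M$, then the least number $\nu$ of generators of $M$ satisfies
\[
\lceil \rho \rceil \leq \nu \leq \lfloor \rho \rfloor + 1.
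\]
\end{proposition}

\begin{proof}
A prime PI factor of $R$ has zero Jacobson radical and finitely many simple modules, all finite-dimensional. So it is a matrix algebra over $\kk$, and $\delta(R) = 0$. The first two statements now follow from Corollary~\ref{serrebass}. The maximum $\rho$ exists by Lemma~\ref{continuity}, and clearly $\nu \geq \rho$. A free module of rank greater than $\rho$ dominates $M$ at every prime, so it maps onto $M$ by Theorem~\ref{main}.
\end{proof}

\begin{remark}
The two bounds on $\nu$ agree unless $\rho$ is an integer. In characteristic zero, Proposition~\ref{few} applies to every factor of the enveloping algebra of a semisimple Lie algebra. It applies to the Weyl algebras, where it recovers Stafford's results quoted in the introduction and the cyclicity of torsion modules \cite{AMP}. It also applies to a three-dimensional Sklyanin algebra whose automorphism has infinite order, since the trivial module is its only finite-dimensional simple module \cite{walton}.
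\end{remark}

\subsection{Generalized Weyl algebras}
Let $S$ be a finitely generated commutative algebra, let $\sigma$ be an automorphism of $S$, and let $f \in S$. The generalized Weyl algebra $A = S(\sigma, f)$ is generated over $S$ by $x$ and $y$, with relations
\[
xs = \sigma(s)x, \qquad ys = \sigma^{-1}(s)y, \qquad xy = f, \qquad yx = \sigma^{-1}(f)
\]
for all $s \in S$. It is a factor of a twice iterated Ore extension of $S$, so it is noetherian of finite Krull dimension. For $m \geq 1$, let $d_m$ be the Krull dimension of $S/(f, \sigma^{-m}(f))$, with $d_m = 0$ if this ring is zero.

The algebras $A(f)$ of \cite{won} have $S = \kk[z]$ and $\sigma(z) = z+1$, in characteristic zero. In that case $S/(f,\sigma^{-m}(f))$ is nonzero exactly when two roots of $f$ differ by $m$. So in general the numbers $d_m$ measure the size of the set of congruent roots.

\begin{proposition}\label{gwa}
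Suppose that $\sigma$ has no finite orbit on the maximal ideals of $S$. Then $\delta(A) \leq \sup_{m \geq 1} d_m/m$. In particular, if $d_m \leq m$ for all $m$, then $\sr A \leq 2$ and every stably free $A$-module of rank at least two is free.
\end{proposition}

\begin{proof}
Let $V$ be a simple $A$-module of finite dimension $m$. If $S$ acts on $v \in V$ by the character $\chi$, then it acts on $vx$ by $\chi\sigma$ and on $vy$ by $\chi\sigma^{-1}$. The characters $\chi\sigma^j$ are distinct, so we can choose such a vector $v \neq 0$ with $vx = 0$. Then $\chi(f) = 0$. The formula $vy^jx = \chi(\sigma^{-j}(f))\,vy^{j-1}$ shows that the vectors $vy^j$ span a submodule. Hence $v, vy, \dots, vy^{m-1}$ is a basis of $V$, while $vy^m = 0$ and $\chi(\sigma^{-m}(f)) = 0$. So $V$ is annihilated by $x^m$, by $y^m$, and by the ideal
\[
\mathfrak{b} = \prod_{j=0}^{m-1} \bigl(\sigma^j(f), \sigma^{j-m}(f)\bigr) \subseteq S.
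\]

Now let $\pp$ be a prime of $A$ of finite degree $m$. The simple $A/\pp$-modules of dimension less than $m$ have a nonzero common annihilator. Since $A/\pp$ is prime with zero Jacobson radical, those of dimension $m$ have common annihilator zero. Thus $\pp$ contains $x^m$, $y^m$ and $\mathfrak{b}$. It follows that $A/\pp$ is a finitely generated right module over $S/\mathfrak{b}$, and so
\[
\dim \pp \leq \Kdim A/\pp \leq \Kdim S/\mathfrak{b} \leq d_m.
\]
This proves the bound on $\delta(A)$. The last statement follows from Corollary~\ref{serrebass}.
\end{proof}

\begin{thebibliography}{AMP26}

\bibitem[AMP26]{AMP} C.~Albert, J.~Moser, and M.~Philipp, \emph{Stafford's conjecture on cyclicity of torsion modules}, arXiv:2611.24577.

\bibitem[Art98]{artamonov} V.~A. Artamonov, \emph{Serre's quantum problem}, Russian Math. Surveys \textbf{53} (1998), no.~4.

\bibitem[AZ94]{AZ} M.~Artin and J.~J. Zhang, \emph{Noncommutative projective schemes}, Adv. Math. \textbf{109} (1994), 228--287.

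\bibitem[Bas64]{bass} H.~Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES \textbf{22} (1964), 5--60.

\bibitem[Bel25]{bellamy} G.~Bellamy, \emph{Module structure of Weyl algebras}, arXiv:2510.19344.

\bibitem[Cou91]{coutinho} S.~C. Coutinho, \emph{Generating modules efficiently over noncommutative Noetherian rings}, Trans. Amer. Math. Soc. \textbf{323} (1991), 843--856.

\bibitem[CH88]{CH} S.~C. Coutinho and M.~P. Holland, \emph{Module structure of rings of differential operators}, Proc. London Math. Soc. (3) \textbf{57} (1988), 417--432.

\bibitem[Dix96]{dixmier} J.~Dixmier, \emph{Enveloping algebras}, Graduate Studies in Mathematics, vol.~11, Amer. Math. Soc., 1996.

\bibitem[EE73]{EE} D.~Eisenbud and E.~G. Evans, Jr., \emph{Generating modules efficiently: theorems from algebraic $K$-theory}, J. Algebra \textbf{27} (1973), 278--305.

\bibitem[ER70]{ER} D.~Eisenbud and J.~C. Robson, \emph{Modules over Dedekind prime rings}, J. Algebra \textbf{16} (1970), 67--85.

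\bibitem[Fla62]{flanders} H.~Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem[For64]{forster} O.~Forster, \emph{\"Uber die Anzahl der Erzeugenden eines Ideals in einem Noetherschen Ring}, Math. Z. \textbf{84} (1964), 80--87.

\bibitem[Goo86]{goodearl} K.~R. Goodearl, \emph{Patch-continuity of normalized Goldie ranks}, Pacific J. Math. \textbf{122} (1986), 83--94.

\bibitem[GW04]{GW} K.~R. Goodearl and R.~B. Warfield, Jr., \emph{An introduction to noncommutative Noetherian rings}, second ed., Cambridge University Press, 2004.

\bibitem[Gor13]{gorchinskiy} S.~O. Gorchinskiy, \emph{Generation of modules and transcendence degree of zero-cycles}, Izv. Math. \textbf{77} (2013), 696--699.

\bibitem[IW09]{IW} N.~Iyudu and R.~Wisbauer, \emph{Non-trivial stably free modules over crossed products}, arXiv:0903.3766.

\bibitem[MR01]{MR} J.~C. McConnell and J.~C. Robson, \emph{Noncommutative Noetherian rings}, Graduate Studies in Mathematics, vol.~30, Amer. Math. Soc., 2001.

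\bibitem[Nis87]{nistor} V.~Nistor, \emph{Stable rank for a certain class of type I $C^*$-algebras}, J. Operator Theory \textbf{17} (1987), 365--373.

\bibitem[Qui76]{quillen} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem[Ser58]{serre} J.-P. Serre, \emph{Modules projectifs et espaces fibr\'es \`a fibre vectorielle}, S\'eminaire Dubreil--Pisot 1957/58, Expos\'e 23.

\bibitem[Sie09]{sierra} S.~J. Sierra, \emph{Rings graded equivalent to the Weyl algebra}, J. Algebra \textbf{321} (2009), 495--531.

\bibitem[Smi11]{smith} S.~P. Smith, \emph{A quotient stack related to the Weyl algebra}, J. Algebra \textbf{345} (2011), 1--48.

\bibitem[Sta76]{st76} J.~T. Stafford, \emph{Completely faithful modules and ideals of simple Noetherian rings}, Bull. London Math. Soc. \textbf{8} (1976), 168--173.

\bibitem[Sta77]{st77} J.~T. Stafford, \emph{Stable structure of noncommutative Noetherian rings}, J. Algebra \textbf{47} (1977), 244--267.

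\bibitem[Sta78]{st78} J.~T. Stafford, \emph{Module structure of Weyl algebras}, J. London Math. Soc. (2) \textbf{18} (1978), 429--442.

\bibitem[Sta80]{st80} J.~T. Stafford, \emph{Projective modules over polynomial extensions of division rings}, Invent. Math. \textbf{59} (1980), 105--117.

\bibitem[Sta81]{st81} J.~T. Stafford, \emph{Generating modules efficiently: algebraic $K$-theory for noncommutative Noetherian rings}, J. Algebra \textbf{69} (1981), 312--346.

\bibitem[Sta85]{st85} J.~T. Stafford, \emph{Stably free, projective right ideals}, Compositio Math. \textbf{54} (1985), 63--78.

\bibitem[Sus76]{suslin76} A.~A. Suslin, \emph{Projective modules over polynomial rings are free}, Dokl. Akad. Nauk SSSR \textbf{229} (1976), 1063--1066.

\bibitem[Sus77]{suslin77} A.~A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR-Izv. \textbf{11} (1977), 221--238.

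\bibitem[Swa67]{swan} R.~G. Swan, \emph{The number of generators of a module}, Math. Z. \textbf{102} (1967), 318--322.

\bibitem[Vas71]{vaserstein} L.~N. Vaserstein, \emph{Stable rank of rings and dimensionality of topological spaces}, Funct. Anal. Appl. \textbf{5} (1971), 102--110.

\bibitem[Wal12]{walton} C.~Walton, \emph{Representation theory of three-dimensional Sklyanin algebras}, Nuclear Phys. B \textbf{860} (2012), 167--185.

\bibitem[War80]{warfield} R.~B. Warfield, Jr., \emph{The number of generators of a module over a fully bounded ring}, J. Algebra \textbf{66} (1980), 425--447.

\bibitem[Won16]{won} R.~Won, \emph{The noncommutative schemes of generalized Weyl algebras}, arXiv:1606.07800.

\end{thebibliography}

\end{document}
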